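\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\var}{var}

\title{The volume spectrum of the disk via multiloops with switchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
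\subjclass[2020]{Primary 53A10; Secondary 49Q20, 53C65, 37C83}

\begin{document}

\begin{abstract}
We compute the Almgren--Pitts $p$-widths of the unit disk for every $p$. The $p$-th width is the maximum of an explicit functional on partitions of the integers up to $p$ into odd parts. It equals the length of a union of diameters and inscribed regular star polygons.

We record a one-cycle by its signs at the collisions of a finite system of chords, and show that families of such data can be carried across a triangle move without increasing the number of sign changes along any chord. This replaces the disk by a cylinder, on which the chords assemble into multiloops. Switching the strands of these multiloops gives the lower bound, and a family of concentric layers gives the matching upper bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The volume spectrum of a compact Riemannian manifold, defined by Gromov \cite{Gro88} and studied by Guth \cite{Gut09}, is a nonlinear counterpart of the spectrum of the Laplacian. Its terms $\omega_1\le\omega_2\le\cdots$, the \emph{$p$-widths}, are min-max values of area on $p$-parameter families of mod $2$ hypersurfaces. They obey a Weyl law \cite{LMN18} and are a main source of minimal hypersurfaces \cite{MN17}, but they are hard to compute. The whole sequence was found for the round sphere by Chodosh and Mantoulidis \cite{CM23}, and for the round projective plane and hemisphere by Marx-Kuo \cite{MK25,MK26}. Very recently Sun \cite{Sun26} found it for flat two-dimensional tori and their finite isometric quotients, which include the square and the equilateral triangle. In this paper, we compute it for the unit disk $D\subset\R^2$.

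This problem goes back to Guth \cite[p.~1974]{Gut09}, who used polynomials to show that $\omega_p(D)\le\pi d$ for $p\le d(d+3)/2$. Chodosh and Mantoulidis \cite{CM23} observed that this bound is not sharp for large $p$, where $\omega_p(D)=\pi\sqrt p+o(\sqrt p)$. Donato \cite{Don22} proved that the first four widths are $2,2,4,4$, and Donato and Montezuma \cite{DM24} proved that $\omega_5(D)>4$. To our knowledge, no exact value was known for $p\ge5$.

For a finitely supported sequence $Y=(Y_0,Y_1,\dots)$ of nonnegative integers, put
\begin{gather*}
I(Y)=\sum_{k\colon Y_k>0}(2Y_k-1),\qquad
\varphi_Y(b)=\min_{k\ge0}\,(\pi k+bY_k),\\
\ell(Y)=2\int_0^{\pi/2}\varphi_Y(b)\sin b\,db .
\end{gather*}

\begin{theorem}[Theorems~\ref{thm-lower} and~\ref{thm-upper}]\label{thm-main}
For every $p\ge1$,
\[
\omega_p(D)=\max\{\ell(Y)\mid I(Y)\le p\}.
\]
\end{theorem}

Replacing $Y$ by its running minimum preserves $\varphi_Y$ and does not increase $I(Y)$. So it is enough to take $Y$ nonincreasing, and the maximum runs over the partitions of the integers up to $p$ into odd parts $2Y_k-1$. The first values, with maximizing sequences, are as follows.
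\[
\begin{array}{c|c|c}
p&\omega_p(D)&Y\\ \hline
1,2&2&(1)\\
3,4&4&(2)\\
5&3\sqrt3&(3)\\
6,7&6&(3,1)\\
8,9&2+3\sqrt3&(4,1)
\end{array}
\qquad\qquad
\begin{array}{c|c|c}
p&\omega_p(D)&Y\\ \hline
10,11&8&(4,2)\\
12,13&4+3\sqrt3&(5,2)\\
14&4+4\sqrt2&(6,2)\\
15&10&(5,3,1)\\
16&6\sqrt3&(6,3)
\end{array}
\]

The billiard conjecture \cite[Conjecture~1]{CC25} states that every width of a smooth bounded planar domain is a sum of lengths of billiard trajectories. Chodosh and Cholsaipant \cite{CC25} proved its analogue for convex polygons. Theorem~\ref{thm-main} implies the conjecture for the disk; see Corollary~\ref{cor-billiard}.

The methods that work for the sphere meet two difficulties in the disk. The polynomial sweepouts are not optimal, so there is no evident candidate for the upper bound. Also, the lengths of the inscribed regular polygons accumulate at $2\pi$, so the widths cannot be identified by counting critical values. Our proof uses no regularity theory and no critical points.

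Our multiloops and switchings resemble, and are named after, those in the free multiloop complex of Krutowski and Yuan \cite{KY23}. They treat a closed motion of $\kappa$ particles as a $\kappa$-sheeted object over a cylinder. Its strands may be reconnected, or \emph{switched}, wherever they collide, at essentially no cost in action. We use none of their Floer theory; our strands are the chords that measure length in Crofton's formula. A cycle is recorded by its signs at the collisions of a finite system of strands, and the role of the action is played by the number of sign changes along each strand. Our main tool says that, for families of cycles, the order in which the strands collide does not matter.

\begin{theorem}[Theorem~\ref{thm-invariance}]\label{thm-tool}
Consider two arrangements of pseudo-chords in $D$ with the same ends. Any bounds on the numbers of sign changes along the strands that are met by a continuous odd family on the first arrangement are also met by such a family, with the same parameter space, on the second.
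\end{theorem}

We use this to bend each chord into a curve on a cylinder that goes down, across and up. The rotations of one chord then form a multiloop that winds $\kappa$ times around the cylinder. Switching splits it into $\kappa$ simple loops with no larger total action, and the signs along the cheapest loop define a trigonometric polynomial of low degree. The Borsuk--Ulam theorem then gives the lower bound. For the upper bound we stack trigonometric polynomials in concentric layers and carry the resulting family back to the straight chords.

Several ingredients are borrowed. The count of sign changes is the upper variation of Gantmacher and Krein \cite{GK02}. Triangle moves on pseudo-chords come from the theory of planar electrical networks \cite{CGV96,CIM98}. The cut-and-paste in Section~\ref{sec-realization} is a simple case of the interpolation technique of Almgren and of Marques and Neves \cite{MN14}. The shape of the formula was suggested by symplectic geometry: the Lagrangian bidisk is a concave toric domain by a theorem of Ramos \cite{Ram17}, and the ECH capacities of such domains are maxima over lattice paths \cite{CCFHR14}. We do not use these two results.

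Theorem~\ref{thm-tool} does not involve rotational symmetry, which leads to the following.

\begin{question}
Can Theorem~\ref{thm-tool} be used to compute the widths of an ellipse, or to prove the billiard conjecture for all convex domains?
\end{question}

\noindent{\bf Structure of the paper.}

Section~\ref{sec-model} sets up sweepouts and arrangements and proves Theorem~\ref{thm-tool}. In Section~\ref{sec-lower} we introduce multiloops and prove the lower bound in Theorem~\ref{thm-main}. In Section~\ref{sec-upper} we construct the layered sweepouts, prove the upper bound, and express the widths as lengths of billiard trajectories.

\section{The arrangement model}\label{sec-model}

\subsection{Sweepouts}
Let $\mathcal C$ be the space of functions $u\in BV(\operatorname{int}D;\{\pm1\})$ with the $L^1$ topology. Let $\M(u)=\frac12|Du|(\operatorname{int}D)$ be the length of the interface of $u$ in the open disk. The space of relative mod $2$ one-cycles of $D$ is $\mathcal C/\{\pm1\}$, with mass $\M$.

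A continuous map from a finite complex $X$ to this space amounts to a double cover $\tX\to X$ and an odd continuous map $\tX\to\mathcal C$, $\xi\mapsto u_\xi$. Let $w\in H^1(X;\Z/2)$ be the class of the cover. The map is a \emph{$p$-sweepout} if $w^p\ne0$ and it has no concentration of mass. The latter means that the length of the interface of $u_\xi$ in balls of radius $r$ tends to $0$ uniformly as $r\to0$. The \emph{$p$-width} is
\[
\omega_p(D)=\inf_{p\text{-sweepouts}}\ \sup_\xi\M(u_\xi);
\]
see \cite{LMN18,CC25}. We use the Borsuk--Ulam theorem in the following form: if there is an odd continuous map $\tX\to\R^d\setminus\{0\}$, then $w^d=0$.

We call $u$ \emph{polygonal} if $\{u=1\}$ is cut out by a closed polygonal region. Such a function is defined at every point. For every $u\in\mathcal C$ and $\varepsilon>0$ there are polygonal functions arbitrarily $L^1$-close to $u$ with mass at most $\M(u)+\varepsilon$; see \cite[Chapter~13]{Mag12}.

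\subsection{Chords}
For $\theta\in\R/2\pi\Z$ and $0<b<\pi/2$, let $c(\theta,b)$ be the chord with ends $e^{i(\theta\pm b)}$. We call $b$ its \emph{half-angle} and $[\theta-b,\theta+b]$ its \emph{arc}. Its distance from the origin is $\cos b$. The measure
\[
d\mu=\tfrac12\sin b\,db\,d\theta
\]
on chords has total mass $\pi$. Crofton's formula \cite{San04} gives
\begin{equation}\label{eq-crofton}
\M(u)=\int N(u,c)\,d\mu(c),\qquad
|y-y'|=\mu\{c\mid c\text{ separates }y\text{ from }y'\}
\end{equation}
for polygonal $u$ and $y,y'\in D$, where $N(u,c)$ is the number of sign changes of $u$ along $c$. A \emph{random chord} is one with law $\mu/\pi$. Two independent random chords meet in a given Borel set $E\subset D$ with probability $|E|/2\pi$, where $|E|$ is the area \cite{San04}.

\subsection{Arrangements and families}

\begin{definition}
An \emph{arrangement} is a finite set $\cA$ of simple arcs in $D$, called \emph{strands}, with distinct ends on $\partial D$. Any two strands are disjoint or cross exactly once, and no three have a common point. The crossing points are called \emph{collisions} and form the set $V(\cA)$. An \emph{edge} is the part of a strand between two consecutive collisions.
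\end{definition}

Chords in general position form an arrangement, which we call \emph{straight}.

For a finite real sequence, let $\var$ be the largest number of sign changes that can be obtained by replacing each zero by $1$ or $-1$. For $g\in\R^{V(\cA)}$ and $c\in\cA$, let $\var_c(g)$ be the variation of the sequence of values of $g$ along $c$. We say that $g'$ \emph{refines} $g$ if it has the sign of $g$ wherever $g\ne0$. Two properties are immediate.
\begin{itemize}
\item[(V1)] If $g'$ refines $g$, then $\var_c(g')\le\var_c(g)$ for all $c$.
\item[(V2)] If a sequence has $z$ zeros and its nonzero terms have $s$ sign changes, then its variation is at most $s+2z$.
\end{itemize}

\begin{definition}
A \emph{budget} is a subset $\cB\subset\Z_{\ge0}^{\cA}$ that is closed under decreasing coordinates. A vector $g$ \emph{respects} $\cB$ if $(\var_c(g))_{c\in\cA}\in\cB$. A \emph{family on $\cA$ over $\tX$ with budget $\cB$} is an odd continuous map $f\colon\tX\to\R^{V(\cA)}$ such that every $f_\xi$ respects $\cB$.
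\end{definition}

For $\delta>0$, let $g^\delta$ be obtained from $g$ by replacing all entries of absolute value less than $\delta$ by $0$.

\begin{lemma}\label{lem-margin}
If $f$ is a family with budget $\cB$, there is $\delta>0$ such that $f_\xi^\delta$ respects $\cB$ for all $\xi$.
\end{lemma}

\begin{proof}
Each $\xi_0$ has a neighborhood on which $f_\xi^\delta$ refines $f_{\xi_0}$ for all sufficiently small $\delta$. Apply (V1) and compactness.
\end{proof}

\begin{lemma}\label{lem-discrete}
Suppose that $\cA$ carries a family over $\tX$ with budget $\cB$, and let $m=\dim X$. There are a triangulation of $X$ and an odd map $a\mapsto\sigma_a\in\{\pm1\}^{V(\cA)}$ on the vertices of the lifted triangulation of $\tX$ with two properties. Each $\sigma_a$ respects $\cB$, and the vectors $\sigma_a$ at the vertices of any one simplex agree outside a set of at most $m$ collisions.
\end{lemma}

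\begin{proof}
Take $\delta$ from Lemma~\ref{lem-margin}. Choose an odd piecewise linear map $g$ whose coordinates differ from those of the given family $f$ by less than $\delta$, with generic values at the vertices. Then $g_\xi$ refines $f_\xi^\delta$, so it respects $\cB$.

By genericity, at most $m$ coordinates of $g$ vanish at any point. After a fine subdivision, all but at most $m$ coordinates therefore have a constant nonzero sign on each simplex. Let $\sigma_a$ be any sign vector refining $g_a$, chosen so that $\sigma_{-a}=-\sigma_a$.
\end{proof}

\subsection{The triangle move}
Suppose that three strands bound a triangle that meets no other strand. A \emph{triangle move} slides one of them across the collision of the other two. Two arrangements \emph{have the same ends} if their strands join the same pairs of boundary points; we then identify their strands. We use the following standard fact \cite{CGV96,CIM98}: \emph{two arrangements with the same ends are related by a finite sequence of isotopies and triangle moves.}

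\begin{theorem}\label{thm-invariance}
Let $\cA$ and $\cA'$ be arrangements with the same ends. If $\cA$ carries a family over $\tX$ with budget $\cB$, then so does $\cA'$.
\end{theorem}

\begin{proof}
It suffices to treat one triangle move, on strands $c_0,c_1,c_2$. Identify the collisions before and after the move by the pairs of strands that produce them. Let $v_k$ be the collision of the two strands other than $c_k$. For $\{i,j,k\}=\{0,1,2\}$, the collisions $v_i,v_j$ are consecutive on $c_k$. The move reverses their order and changes nothing else.

Let $f$ be the given family and take $\delta$ from Lemma~\ref{lem-margin}. Put
\[
a_i=\max\{-1,\min\{1,f_\xi(v_i)/\delta\}\},\qquad
a_i'=a_0+a_1+a_2-\tfrac12a_i .
\]
Define $f'_\xi(v_i)=a_i'$, and $f'_\xi=f_\xi$ at all other collisions. The map $f'$ is odd and continuous. Since $|a_k|\le1$, for $i\ne j$ we have
\begin{equation}\label{eq-majority}
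a_i=a_j=1\ \Rightarrow\ a_i',a_j'>0,\qquad
a_i=a_j=-1\ \Rightarrow\ a_i',a_j'<0 .
\end{equation}
Let $\bar a_i=a_i$ if $|a_i|=1$, and $\bar a_i=0$ otherwise. This is the sign of $f_\xi^\delta(v_i)$. We claim that for all $s,t\in\{\pm1\}$ and $i\neq j$,
\begin{equation}\label{eq-four}
\var(s,a_j',a_i',t)\le\var(s,\bar a_i,\bar a_j,t).
\end{equation}
By oddness we may assume that $s=1$.

If $t=1$, both sides are $0$ or $2$. The right side is $0$ only if $a_i=a_j=1$, and then so is the left side by \eqref{eq-majority}.

If $t=-1$, both sides are $1$ or $3$. Suppose that the left side is $3$, that is, $a_j'\le0\le a_i'$. Since $a_i'-a_j'=(a_j-a_i)/2$, we get $a_i\le a_j$. If $a_i=1$, then $a_j=1$, and if $a_j=-1$, then $a_i=-1$. Both cases contradict \eqref{eq-majority}. Hence $\bar a_i\le0\le\bar a_j$, and the right side is $3$. This proves \eqref{eq-four}.

Adding a zero at an end of a nonempty sequence raises its variation by exactly one. So, in comparing the variations along $c_k$, we may assume that the pair $v_i,v_j$ has a neighbor on each side. Fix any choice of signs for the zero entries outside this pair and apply \eqref{eq-four}. Together with (V1), this gives $\var_{c_k}(f'_\xi)\le\var_{c_k}(f^\delta_\xi)$. The same inequality holds on all other strands by (V1). Thus $f'_\xi$ respects $\cB$.
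\end{proof}

\subsection{The cylindrical arrangement}\label{sec-cylinder}
Regard $D\setminus\{0\}$ as a cylinder, in which the point $(\cos t)e^{i\theta}$ has \emph{angle} $\theta$ and \emph{depth} $t\in[0,\pi/2)$. Given a straight arrangement, assign distinct positive depths to its chords, so that a chord with a larger half-angle has a larger depth. Replace the chord $c(\theta,b)$ of depth $d$ by the curve that goes down to depth $d$ at angle $\theta-b$, across to angle $\theta+b$, and back up. We call the two vertical parts the \emph{legs} and the horizontal part the \emph{rung}.

Two such curves meet only where the rung of the shallower one crosses a leg of the deeper one. The arc of the shallower chord is no longer than either of the two boundary arcs cut off by the deeper chord. So it contains at most one end of the deeper chord, and the two curves cross at most once. We obtain a \emph{cylindrical arrangement} with the same ends as the straight one. Each of its collisions lies on exactly one leg and one rung.

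\section{The lower bound}\label{sec-lower}

\begin{theorem}\label{thm-lower}
If $I(Y)\le p$, then $\omega_p(D)\ge\ell(Y)$.
\end{theorem}

We argue by contradiction. Suppose that a $p$-sweepout $u\colon\tX\to\mathcal C$ satisfies $\M(u_\xi)\le\ell(Y)-17\varepsilon$ for all $\xi$, with $\varepsilon>0$. Then $\ell(Y)>0$ and $Y_0\ge1$. Write $\varphi=\varphi_Y$, $\Phi=\varphi(\pi/2)=\max\varphi$ and $m=\dim X$. Fix $\eta$ and integers $J,n$ with
\begin{equation}\label{eq-constants}
\eta=\min\Big\{\frac16,\frac{\varepsilon}{6\Phi}\Big\},\qquad
J\ge1+\frac{\Phi}{\pi\eta},\qquad
n>\max\Big\{\frac{2m}{\eta},\frac{2\pi Y_0}{\varepsilon}\Big\}.
\end{equation}

\subsection{Multiloops and switching}

\begin{definition}
The \emph{multiloop} $\cN(\theta,b)$ is the set of $n$ chords $c_j=c(\theta+2\pi j/n,b)$, $j\in\Z/n$, or the set of strands with the same ends. Its \emph{degree} is $\kappa=\lfloor nb/\pi\rfloor$. A multiloop $\cN$ of half-angle $b$ contained in an arrangement is \emph{cheap} for a vector $g$ if
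\[
\frac{\pi}{2n}\sum_{c\in\cN}\var_c(g)\le\varphi(b)-4\varepsilon .
\]
\end{definition}

Since $\varphi(b)\le Y_0b$, a cheap multiloop has $b\ge4\varepsilon/Y_0>8\pi/n$.

\begin{lemma}\label{lem-switching}
Let a cylindrical arrangement contain a multiloop $\cN$ of half-angle $b\ge2\pi/n$, whose depths lie in $[\alpha,\alpha']$. Then there are $\kappa$ edge-disjoint simple closed curves, made of edges of $\cN$ at depths in $[\alpha,\alpha']$, each of which goes once around the cylinder with nondecreasing angle.
\end{lemma}

\begin{proof}
The ends of the strands are distinct, so $nb/\pi\notin\Z$. Hence $\gamma=2\pi\kappa/n$ satisfies $2b-2\pi/n<\gamma<2b$, and the strand $c_j$ crosses both $c_{j-\kappa}$ and $c_{j+\kappa}$. Orient each strand in the direction of increasing angle, and measure angles on $c_j$ from its first leg.

The collision with $c_{j-\kappa}$ has angle $0$ or $2b-\gamma$. The collision with $c_{j+\kappa}$ has angle $\gamma$ or $2b$. Since $2b-\gamma<2\pi/n\le\gamma$, the former comes first. Both have depth in $[\alpha,\alpha']$, and so does the part $P_j$ of $c_j$ between them.

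The path $P_j$ ends where $P_{j+\kappa}$ begins. So these paths form a system of closed walks, along which the angle is nondecreasing and increases by $n\gamma=2\pi\kappa$ in total. Whenever one of the walks visits a collision twice, switch its two passages there, which splits it in two. This ends with edge-disjoint simple closed curves that use the same directed edges. Each has winding number $0$ or $1$, and the winding numbers add up to $\kappa$.
\end{proof}

\subsection{From sweepouts to multiloops}

\begin{proposition}\label{prop-sampling}
There are a straight arrangement $\cA$, which is a union of multiloops with distinct half-angles, and an odd continuous map $f\colon\tX\to\R^{V(\cA)}$ such that at least $J$ of these multiloops are cheap for each $f_\xi$.
\end{proposition}

\begin{proof}
Let $\delta>0$ be small; it will be fixed below. Embed $X$ in some $\R^N$. Cover it by the open balls $U_i$ of radius $\rho$ centered at a maximal $\rho$-separated subset. Each $U_i$ meets at most $\Delta=5^N$ others, which we call its neighbors.

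For small $\rho$ we can choose polygonal functions $u_i$ with $\M(u_i)\le\ell(Y)-16\varepsilon$ such that, for every $\xi$ over $U_i$,
\[
\|u_\xi-s_i(\xi)u_i\|_{L^1}<\delta
\]
for some sign $s_i(\xi)$. If $\delta<1$, this sign is unique, locally constant and odd. Moreover, $s_{ij}=s_i(\xi)s_j(\xi)$ is constant over $U_i\cap U_j$. The set $E_{ij}=\{u_i\ne s_{ij}u_j\}$ has area less than $\delta$.

Choose a multiloop $\cN(\theta,b)$ with $(\theta,b)$ distributed according to $\mu/\pi$. By \eqref{eq-crofton}, the random variable
\[
\varphi(b)-\frac{\pi}{2n}\sum_{c\in\cN(\theta,b)}N(u_i,c)
\]
has mean $\frac12(\ell(Y)-\M(u_i))\ge8\varepsilon$. It is at most $\Phi$, so it is at least $4\varepsilon$ with probability at least $q=4\varepsilon/\Phi$. For each $i$, let $\cA_i$ consist of $J$ random multiloops conditioned on this event, with all choices independent.

For neighbors $i,j$, consider the event that a chord of $\cA_i$ meets a chord of $\cA_j$ in $E_{ij}$. Its probability is at most $\beta=(Jn/q)^2\delta$. It is jointly independent of all the other such events apart from at most $2\Delta$ of them. Fix $\delta$ so that $e\beta(2\Delta+1)\le1$. By the Lov\'asz local lemma \cite{AS16}, with positive probability none of these events occurs.

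Almost surely the chords are in general position, the multiloops have distinct half-angles, and each $c\in\cA_i$ is transverse to the interface of $u_i$ and misses its corners. Fix such an outcome, and put $\cA=\bigcup_i\cA_i$. Take a partition of unity $(t_i)$ subordinate to $(U_i)$, and define
\[
f_\xi(v)=\sum_{i\colon v\text{ lies on a chord of }\cA_i}t_i(\xi)\,s_i(\xi)\,u_i(v).
\]
This map is odd and continuous.

Given $\xi$, choose $i$ with $t_i(\xi)>0$, and let $v$ be a collision on a chord of $\cA_i$. The sum has at most one other nonzero term, with index $j$ say. In that case $v\notin E_{ij}$, so the two terms have the same sign. Hence $f_\xi(v)$ has the sign of $s_i(\xi)u_i(v)$. It follows that $\var_c(f_\xi)\le N(u_i,c)$ for all $c\in\cA_i$, so the $J$ multiloops of $\cA_i$ are cheap for $f_\xi$.
\end{proof}

Number the multiloops $\cN_1,\dots,\cN_K$ by increasing half-angle. Choose a cylindrical arrangement in which the depths of $\cN_r$ lie in a \emph{slab} $[\alpha_r,\alpha_r']$, with $\alpha_r'<\alpha_{r+1}$. The condition that at least $J$ multiloops are cheap defines a budget. By Theorem~\ref{thm-invariance} and Lemma~\ref{lem-discrete}, we obtain a triangulation of $\tX$ and sign vectors $\sigma_a$ on the cylindrical arrangement, each of which has at least $J$ cheap multiloops. We work on the cylinder for the rest of this section.

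\subsection{The travel function}
Let $\sigma$ be a sign vector. Call an edge \emph{active} if $\sigma$ has opposite signs at its ends. For $r\le r'$, let $t(r,r')$ be $1/2n$ times the number of active edges that lie on the $2n$ legs of $\cN_{r'}$, entirely at depths less than $\alpha_r$. The \emph{travel} of $\sigma$ down to the $r$-th slab is
\[
x_r(\sigma)=\min_{r'\ge r}t(r,r').
\]
It is nondecreasing in $r$. Changing $\sigma$ at one collision changes each $t(r,r')$, and hence each $x_r$, by at most $1/n$.

\begin{lemma}\label{lem-visit}
Suppose that at least $J$ multiloops are cheap for $\sigma$. Then there are an index $r<K$, an integer $k\ge0$, and a curve $Z$ given by Lemma~\ref{lem-switching} for $\cN_r$, such that
\begin{enumerate}
\item $(1-3\eta)k\le x_r(\sigma)\le x_{r+1}(\sigma)\le(1-3\eta)(k+1)+\eta$;
\item $Z$ has $2y$ active edges, where $y<Y_k$.
\end{enumerate}
\end{lemma}

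\begin{proof}
Let $r_1<\dots<r_J$ be indices of cheap multiloops. For each of them,
\[
0\le x_{r_j}\le t(r_j,r_j)\le\frac1{2n}\sum_{c\in\cN_{r_j}}\var_c(\sigma)\le\frac\Phi\pi .
\]
By \eqref{eq-constants}, there is $j<J$ with $x_{r_{j+1}}-x_{r_j}\le\eta$. Put $r=r_j$ and $k=\lfloor x_r/(1-3\eta)\rfloor$. Then $x_{r+1}\le x_r+\eta$, which gives (1).

Let $b$ and $\kappa$ be the half-angle and the degree of $\cN_r$. Among the $\kappa$ curves of Lemma~\ref{lem-switching}, let $Z$ have the fewest active edges. Their number is even, say $2y$. The edges of these curves are distinct from those counted by $t(r,r)$, so
\[
\sum_{c\in\cN_r}\var_c(\sigma)\ge2n\,x_r+2\kappa y .
\]
Since $\cN_r$ is cheap and $\pi\kappa/n>b-\pi/n$, we obtain
\[
\pi x_r+y\,(b-\pi/n)\le\varphi(b)-4\varepsilon .
\]
As $b>8\pi/n$ and $\varphi(b)\le Y_0b$, this forces $y\le2Y_0$. Hence $y\pi/n\le\varepsilon$ by \eqref{eq-constants}. Also
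\[
\pi k\le(1+6\eta)\pi x_r\le\pi x_r+6\eta\Phi\le\pi x_r+\varepsilon .
\]
Therefore $\pi k+by<\varphi(b)\le\pi k+bY_k$, which gives (2).
\end{proof}

\subsection{The odd map}
Let $P_k$ be the space of real trigonometric polynomials of degree less than $Y_k$, with $P_k=0$ if $Y_k=0$. Then $\dim\bigoplus_kP_k=I(Y)$.

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
For each vertex $a$, choose $r(a)$, $k(a)$ and $Z_a$ by applying Lemma~\ref{lem-visit} to $\sigma_a$. Make the same choices for $a$ and $-a$.

Every leg of a multiloop deeper than $\cN_{r(a)}$ meets $Z_a$ exactly once, at a collision. These collisions occur along $Z_a$ in the cyclic order of their angles. So their signs under $\sigma_a$ change $2y'$ times around the circle, with $y'<Y_{k(a)}$. Choose one angle $\theta_j$ in each gap where the sign changes. One of the two functions
\[
\pm\prod_{j=1}^{2y'}\sin\frac{\theta-\theta_j}{2}
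\]
is then an element $T_a\in P_{k(a)}$ with the following property. At the angle of each of these legs, $T_a$ has the sign of $\sigma_a$ at the collision of that leg with $Z_a$. We arrange that $T_{-a}=-T_a$.

Extend $a\mapsto T_a$ linearly over simplices to an odd map
\[
T\colon\tX\longrightarrow\bigoplus_kP_k .
\]
We claim that $T$ has no zero. Take a point in the interior of a simplex $F$. Fix a vertex $a_0$ of $F$, put $k=k(a_0)$ and $\sigma=\sigma_{a_0}$, and let $F'$ be the set of vertices $a$ of $F$ with $k(a)=k$. The $P_k$-component of $T$ at our point is a positive combination of the $T_a$, $a\in F'$.

Let $r_-$ and $r_+$ be the least and the greatest value of $r(a)$ on $F'$. The vectors $\sigma_a$, $a\in F'$, agree outside a set $S$ of at most $m$ collisions. So Lemma~\ref{lem-visit}(1) gives
\[
x_{r_++1}(\sigma)-x_{r_-}(\sigma)\le1-2\eta+\frac{2m}n .
\]
Choose $r'\ge r_++1$ with $t(r_++1,r')=x_{r_++1}(\sigma)$. Since $t(r_-,r')\ge x_{r_-}(\sigma)$,
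\[
t(r_++1,r')-t(r_-,r')\le1-2\eta+\frac{2m}n<1-\frac m{2n},
\]
where the last step uses \eqref{eq-constants}. Thus fewer than $2n-m$ legs of $\cN_{r'}$ contain an active edge at depths in $[\alpha_{r_-},\alpha_{r_++1})$. At most $m$ legs meet $S$.

Hence some leg of $\cN_{r'}$ misses $S$ and has the same sign under $\sigma$ at all its collisions in that range of depths. It meets every $Z_a$, $a\in F'$, within this range. So all the $T_a$, $a\in F'$, have the same nonzero sign at the angle of this leg. This proves the claim.

By the Borsuk--Ulam theorem, $w^{I(Y)}=0$. Since $I(Y)\le p$, this contradicts $w^p\ne0$.
\end{proof}

\section{The upper bound}\label{sec-upper}

Put $L_p=\max\{\ell(Y)\mid I(Y)\le p\}$.

\begin{theorem}\label{thm-upper}
For every $p\ge1$ we have $\omega_p(D)\le L_p$.
\end{theorem}

The parameter space is the double cover $S^p\to\R P^p$, for which $w^p\ne0$. Throughout this section, $C$ denotes constants that depend only on $p$.

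\subsection{The layers}

\begin{lemma}\label{lem-polynomials}
There are odd continuous maps $T_0,\dots,T_p$ from $S^p$ to the nonzero real trigonometric polynomials of degree at most $p$, and even upper semicontinuous functions $Y_0,\dots,Y_p\colon S^p\to\Z_{\ge0}$, such that for every $\xi$,
\[
\deg T_k(\xi)\le Y_k(\xi),\qquad I\big(Y_0(\xi),\dots,Y_p(\xi),0,0,\dots\big)\le p .
\]
\end{lemma}

\begin{proof}
Let $e_0,e_1,e_2,\dots$ be $1,\cos\theta,\sin\theta,\cos2\theta,\dots$, so that $\deg e_j=\lceil j/2\rceil$. Choose linear forms $\lambda_{kj}$ on $\R^{p+1}$, for $0\le k,j\le p$, any $p+1$ of which are independent. By compactness, there is $\delta>0$ such that at each point of $S^p$ at most $p$ of them have absolute value at most $\delta$.

Let $j_k(\xi)$ be the least $j$ with $|\lambda_{kj}(\xi)|>\delta$. This function is even and upper semicontinuous, and $\sum_kj_k(\xi)\le p$. Put $Y_k=\lceil j_k/2\rceil$ and
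\[
T_k(\xi)=\sum_{j=0}^p\lambda_{kj}(\xi)\prod_{i<j}\max\{0,\delta-|\lambda_{ki}(\xi)|\}\;e_j .
\]
The terms with $j>j_k(\xi)$ vanish. The term with the least $j$ such that $\lambda_{kj}(\xi)\ne0$ does not. Finally, $2Y_k-1\le j_k$.
\end{proof}

We will place $T_k$ in the $k$-th of $p+1$ concentric layers. A choice of layers is a vector $\beta$ with $0\le\beta_1\le\dots\le\beta_p\le\pi/2$. The depth $b$ belongs to the layer $k_\beta(b)=\#\{j\mid\beta_j<b\}$. Put
\[
E(Y,\beta)=2\int_0^{\pi/2}\big(\pi k_\beta(b)+b\,Y_{k_\beta(b)}\big)\sin b\,db .
\]

\begin{lemma}\label{lem-depths}
There is an even continuous choice of layers $\beta(\xi)$ such that $E(Y(\xi),\beta(\xi))\le L_p$ for all $\xi\in S^p$.
\end{lemma}

\begin{proof}
First fix $Y$ with $I(Y)\le p$. Some $Y_k$ with $k\le p$ vanishes, so the minimum defining $\varphi_Y(b)$ is attained with $k\le p$. Suppose that it is attained by $k$ at $b$ and by $k'$ at $b'>b>0$. Adding the two inequalities gives $Y_k\ge Y_{k'}$, and then the first of them gives $k\le k'$. So the minimizing index is nondecreasing in $b$. Hence there is $\beta$ with $E(Y,\beta)=\ell(Y)\le L_p$.

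Use the coordinates $s_j=\sin\beta_j-\beta_j\cos\beta_j\in[0,1]$, and put $s_0=0$ and $s_{p+1}=1$. Then
\[
E(Y,\beta)=2\sum_{k=0}^pY_k(s_{k+1}-s_k)+2\pi\sum_{j=1}^p\cos\beta_j .
\]
Since $d(\cos\beta_j)/ds_j=-1/\beta_j$ is increasing, $E$ is convex in $(s_1,\dots,s_p)$. It is also nondecreasing in each $Y_k$.

By upper semicontinuity, the layers chosen above for $Y(\xi_0)$ satisfy $E(Y(\xi),\beta)\le L_p$ for all $\xi$ near $\pm\xi_0$. Combine these local choices, in the coordinates $s_j$, by a partition of unity on $\R P^p$.
\end{proof}

\subsection{The layered family}

\begin{proposition}\label{prop-layered}
Take a straight arrangement whose chords have distinct half-angles, and form the cylindrical arrangement in which depth equals half-angle. There is an odd continuous map $f$ from $S^p$ to the vectors on this arrangement such that, for every $\xi$:
\begin{enumerate}
\item $\var_c(f_\xi)\le C$ for all strands $c$;
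\item for all but at most $C$ strands $c$,
\[
\var_c(f_\xi)\le2k+\#\{\text{zeros of }T_k(\xi)\text{ in the arc of }c\},
\]
where $k=k_{\beta(\xi)}(b)$ and $b$ is the half-angle of $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\rho>0$ so that the closed $\rho$-neighborhoods of the angles of the legs are disjoint, and likewise for the depths of the rungs. Move the angle of each collision $v$ by less than $\rho$ to a value $\hat\theta_v$, so that these values are strictly monotone along each leg. Move its depth by less than $\rho$ to a value $\hat b_v$, so that these values are strictly monotone along each rung. Then the $\hat\theta_v$ are all distinct, and so are the $\hat b_v$. Both are monotone along each of the three parts of a strand.

With $\beta=\beta(\xi)$ and $k=k_\beta(\hat b_v)$, put
\[
f_\xi(v)=T_k(\xi)(\hat\theta_v)\prod_{j=1}^p|\hat b_v-\beta_j| .
\]
This is odd in $\xi$. It is continuous because the product vanishes wherever $k$ jumps.

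Fix $\xi$, and let $\Theta$ be the set of zeros of all the $T_k(\xi)$. It has at most $C$ elements, so $f_\xi$ vanishes at no more than $C$ collisions. Along a strand, the sign of $f_\xi$ can change only when $\hat\theta$ passes a point of $\Theta$ or $\hat b$ passes some $\beta_j$. By monotonicity, each of these values is passed at most five times. Now (1) follows from (V2).

Call a strand exceptional if $f_\xi$ vanishes at one of its collisions, or the angle of one of its legs is within $\rho$ of $\Theta$, or its depth is within $\rho$ of some $\beta_j$. There are at most $C$ exceptional strands.

Let $c$ be any other strand, and let $k$ be as in (2). Insert the values of $T_k(\xi)$ at the two corners of $c$ into the sequence of values along $c$. This does not decrease the variation. Along each leg, down to the corner, the sign changes only when the layer changes, so at most $k$ times. Along the rung, the sign is that of $T_k(\xi)$ at an increasing sequence of angles in the arc of $c$. This proves (2).
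\end{proof}

\subsection{The realization by cycles}\label{sec-realization}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
Fix a small $r>0$. Choose a straight arrangement $\cG$, with distinct half-angles, that cuts $D$ into cells of diameter less than $r$. We call it the \emph{grid}. Let $S_1,\dots,S_h$ be the cells whose closures miss $\partial D$. They are convex polygons of perimeter at most $\pi r$, and their closures cover the concentric disk of radius $1-r$.

Let $\cW$ consist of the first $M$ terms of a sequence of independent random chords. We write $o(1)$ for quantities that tend to $0$ as $M\to\infty$, uniformly in $\xi$, with $p$, $r$ and $\cG$ fixed. Consider sets $R$ of chords of the following three kinds:
\begin{itemize}
\item those that separate two given points;
\item those with half-angle in a given interval;
\item those with half-angle in a given interval whose arc contains a given angle.
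\end{itemize}
These are semialgebraic sets of bounded complexity, so they form a Vapnik--Chervonenkis class. By the uniform law of large numbers \cite{VC71}, almost surely
\begin{equation}\label{eq-lln}
\sup_R\Big|\frac\pi M\#(\cW\cap R)-\mu(R)\Big|=o(1).
\end{equation}
Fix a sequence for which this holds and for which $\cA=\cG\cup\cW$ is always in general position, with distinct half-angles. By \eqref{eq-crofton} and \eqref{eq-lln}, the edges of $\cA$ on grid chords have length $o(1)$.

\smallskip
\noindent{\bf Step 1: a family on the straight arrangement.}
Apply Proposition~\ref{prop-layered} to $\cA$. As a function of the chord $c$, the bound in part (2) is a sum of at most $C$ indicator functions of sets of the last two kinds. The polynomial $T_k(\xi)$ has at most $2Y_k(\xi)$ zeros. Each of them lies in the arc of $c(\theta,b)$ for a set of $\theta$ of measure $2b$. So the $\mu$-integral of the bound is at most $E(Y(\xi),\beta(\xi))\le L_p$. By \eqref{eq-lln}, the vectors $g=f_\xi$ satisfy
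\begin{equation}\label{eq-budget}
\var_c(g)\le C\quad(c\in\cA),\qquad
\frac\pi M\sum_{c\in\cW}\var_c(g)\le L_p+o(1).
\end{equation}
These inequalities define a budget. By Theorem~\ref{thm-invariance} and Lemma~\ref{lem-discrete}, there are a symmetric triangulation of $S^p$ and sign vectors $\sigma_a$ on the \emph{straight} arrangement $\cA$ that satisfy \eqref{eq-budget}. On each simplex they agree outside at most $p$ collisions.

Define a sign function $\tau_a$ on each grid chord by taking the value of $\sigma_a$ at the nearest collision on that chord. If $a$ and $a'$ lie in a common simplex, then
\begin{equation}\label{eq-traces}
\|\tau_a-\tau_{a'}\|_{L^1(\partial S_j)}=o(1)\qquad(j=1,\dots,h).
\end{equation}

\smallskip
\noindent{\bf Step 2: filling the cells.}
Let $S$ be one of the cells $S_j$, and let $\tau$ be a sign function on $\partial S$. For a polygonal function $u$ on $S$, put
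\[
F_S(u,\tau)=\M(u;S)+\frac12\int_{\partial S}|u-\tau|,\qquad
m_S(\tau)=\inf_uF_S(u,\tau).
\]
Here $\M(u;S)$ is the length of the interface in the interior of $S$, and the integral uses the inner trace of $u$. Both $F_S$ and $m_S$ are Lipschitz in $\tau\in L^1(\partial S)$, and $m_S\le\pi r$. We claim that
\begin{equation}\label{eq-fill}
\sum_{j=1}^hm_{S_j}(\tau_a)\le L_p+o(1).
\end{equation}

Each face of $\cA$ inside a cell has an even number of edges along which $\sigma_a$ changes sign. Join their midpoints in pairs inside the face. In each cell these connections link up into closed curves, which we discard, and paths whose ends pair off the jumps of $\tau_a$ on the boundary of the cell. By \eqref{eq-budget}, there are at most $C\,\#\cG$ such paths in all.

A path from $y$ to $y'$ crosses every chord of $\cW$ that separates $y$ from $y'$. All the paths together cross a chord $c\in\cW$ at most $\var_c(\sigma_a)$ times. By \eqref{eq-crofton}, \eqref{eq-lln} and \eqref{eq-budget}, the sum of the distances $|y-y'|$ over all the paths is at most $L_p+o(1)$.

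In each cell, replace every path by the segment $[y,y']$. Take a function $u$ that changes sign across these segments. With the correct overall sign, its trace equals $\tau_a$ except along those segments that lie in the boundary of the cell. Thus $F_S(u,\tau_a)$ is at most the total length of the segments in $S$. This proves \eqref{eq-fill}.

For every vertex $a$ and every cell $S$, choose a polygonal function $u_a^S$ with $F_S(u_a^S,\tau_a)\le m_S(\tau_a)+1/M$. Do this so that $u_{-a}^S=-u_a^S$.

\smallskip
\noindent{\bf Step 3: interpolation.}
For $y\in S_j$, put $q(y)=(j-1+z_j(y))/h$. Here $z_j$ is the first coordinate, rescaled affinely to have range $[0,1]$ on the closure of $S_j$. Fix a total order on the vertices of $\R P^p$. It orders the vertices $a_0,\dots,a_d$ of every simplex of $S^p$. For the point $\xi$ with barycentric coordinates $t_0,\dots,t_d$, define
\[
u_\xi(y)=u_{a_i}^{S_j}(y)\qquad\text{if }y\in S_j\text{ and }t_0+\dots+t_{i-1}\le q(y)<t_0+\dots+t_i .
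\]
This family is odd and $L^1$-continuous. Each interface lies in the union of a fixed finite set of segments and at most $p$ vertical segments. So there is no concentration of mass.

The jump of $u_\xi$ across a side shared by two cells is bounded by the two boundary terms computed with $\tau_{a_0}$. Hence the length of its interface in the interior of the union of the closed cells is at most
\[
\sum_{j=1}^hF_{S_j}(u_\xi,\tau_{a_0}).
\]
On all but at most $p$ cells $S$, the function $u_\xi$ equals a single $u_{a_i}^S$. For these cells, \eqref{eq-traces} gives
\[
F_S(u_\xi,\tau_{a_0})\le m_S(\tau_{a_0})+o(1).
\]
In each remaining cell, $u_\xi$ is assembled from at most $p+1$ functions, each of mass at most $\pi r+o(1)$, along at most $p$ cuts of length less than $r$. Such a cell contributes at most $Cr+o(1)$. By \eqref{eq-fill}, the total is at most $L_p+Cr+o(1)$.

Restrict the family to the disk of radius $1-r$ and rescale. We obtain a $p$-sweepout of $D$, and therefore
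\[
(1-r)\,\omega_p(D)\le L_p+Cr+o(1).
\]
Let $M\to\infty$, and then $r\to0$.
\end{proof}

Theorems~\ref{thm-lower} and~\ref{thm-upper} together prove Theorem~\ref{thm-main}.

\subsection{The billiard trajectories}

\begin{corollary}\label{cor-billiard}
Every width $\omega_p(D)$ is the total length of finitely many diameters and closed billiard trajectories, possibly with repetitions.
\end{corollary}

\begin{proof}
Let $Y$ attain the maximum in Theorem~\ref{thm-main}. The function $\varphi_Y$ is concave and piecewise linear on $[0,\pi/2]$, and it vanishes at $0$. Each of its pieces has the form $\pi k+yb$ with $k,y\in\Z_{\ge0}$. At a break point $b_i\in(0,\pi/2)$, the pair $(k,y)$ changes to $(k+k_i,y-n_i)$, where $k_i,n_i$ are positive integers with $b_i=\pi k_i/n_i$. If $d$ is the last slope, then
\[
\varphi_Y(b)=d\,b+\sum_i\min\{n_ib,\pi k_i\},
\qquad\text{so}\qquad
\ell(Y)=2d+\sum_i2n_i\sin\frac{\pi k_i}{n_i}.
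\]
The first term is the length of $d$ diameters. The $i$-th term of the sum is the length of the inscribed regular star polygon $\{n_i/k_i\}$, which is a union of $\gcd(n_i,k_i)$ closed billiard trajectories.
\end{proof}

\end{document}
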